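# Curves of genus at least two have no new points over almost all quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve of genus at least $2$ over a number field $k$. We prove that $C(F)=C(k)$ for $100\%$ of quadratic extensions $F/k$, and we prove the analogue for integral points on every hyperbolic curve. This settles the degree two case of the statistical Diophantine stability conjecture of Khawaja and Siksek. In particular, $100\%$ of the quadratic twists of any hyperelliptic curve of genus at least $2$ have no rational points other than Weierstrass points.

## 1. Introduction

Let $k$ be a number field. Call a set of quadratic extensions $F/k$ *negligible* if, for some $\delta>0$, it contains $O(X/(\log X)^{\delta})$ fields whose relative discriminant has norm at most $X$. There are $\gg X$ quadratic extensions in this range, even if finitely many completions are prescribed. So a negligible set has density zero in every such family.

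**Theorem 1.1.** *Let $C/k$ be a smooth projective geometrically connected curve of genus at least $2$. Then $C(F)=C(k)$ for all quadratic $F/k$ outside a negligible set.*

This is the projective case of the following result. A smooth geometrically connected curve of genus $g$ with $r$ geometric punctures is *hyperbolic* if $2g-2+r>0$.

**Theorem 1.2.** *Let $U/k$ be a hyperbolic curve, $S_0$ a finite set of places, and $\mathcal U$ a separated model of finite type over $\mathcal O_{k,S_0}$. For all quadratic $F/k$ outside a negligible set, every point of $\mathcal U(\mathcal O_{F,S_0})$ is defined over $k$.*

These theorems prove Conjectures 3 and 2 of Khawaja and Siksek [KS] for all families of degree two. A solution of $dy^2=f(x)$ gives the point $(x,y\sqrt d)$ on $y^2=f(x)$, so Theorem 1.1 has the following consequence.

**Corollary 1.3.** *Let $f\in\mathbb Q[x]$ be separable of degree at least $5$. There is $\delta>0$ such that $dy^2=f(x)$ has a rational solution with $y\ne0$ for only $O(X/(\log X)^\delta)$ squarefree integers $|d|\le X$.*

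This is the density zero statement predicted by Granville's conjecture [Gr]. It also answers Question 1.1 of König and Legrand [KL] for the group $\mathbb Z/2\mathbb Z$, in the form they expect.

### Previous results

The conclusion of Theorem 1.1 was known over $\mathbb Q$ for the following curves with infinitely many quadratic points.

* Khawaja and Siksek [KS] treat $y^2=f(x)$ when $\deg f$ is even and some Galois element fixes no root of $f$. In genus $2$ they need the Jacobian to have rank zero. In genus $3$ they need it to be simple or of rank zero.
* Mocanu and Ţurcaş [MT] treat double covers of elliptic curves of genus at least $6$ when some Galois element fixes no branch point. They also treat three modular curves of smaller genus.

König and Legrand [KL] proved the density zero statement of Corollary 1.3 for almost all $f$ of a given even degree. All these results rest on a local obstruction: a positive proportion of primes cannot ramify in $F$. That obstruction is absent when there is a rational branch point, for instance whenever $\deg f$ is odd.

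For general $f$, Granville [Gr] obtained a power saving in genus at least $3$, assuming the $abc$ conjecture. Results on ranks in twist families, such as Smith's [Sm], do not exclude points on the twists of positive rank.

Our theorems are unconditional and need no hypothesis on branch points or Jacobians. They cover $X_0(37)$, which is excluded in [KS], and $X_1(16)$, where local methods fail [BD]. We do not obtain the power saving that Granville predicts, and we do not treat degrees above two.

### Method

The starting point is the method of Fouvry, Koymans and Pagano [FKP] for the $4$-rank of the class group of $\mathbb Q(i,\sqrt n)$. They count factorizations of the rational integer $n$ in a larger field, subject to quadratic residue conditions. Oscillation of residue symbols shows that, for almost all $n$, only a systematic family of factorizations survives. The outcome is governed by the balance, for each splitting type of prime, between the number of choices and the number of conditions.

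Section 3 proves a version of this principle for an arbitrary Galois module over $\mathbb F_2$. We then apply it to descent on a curve instead of to a class group. The local choices coming from a curve do not form an affine space, so the conditions outnumber them. The surviving factorizations are so degenerate that Faltings' theorem applies. Sections 4 and 5 do this for double covers of $\mathbb P^1$ and of elliptic curves. Section 6 applies the principle to a nilpotent quotient of the fundamental group, which reduces the general case to these two.

The notion of linked variables comes from Heath-Brown [HB] and Fouvry–Klüners [FK]. Symbols for general Galois modules appear in [Sm].

## 2. Notation and standard estimates

We write $|\mathfrak a|$ for the absolute norm of an ideal and $G_L$ for the absolute Galois group of $L$. The letters $p,q$ denote primes of $k$. The characters $\chi_F$ of $F/k$ and $\chi_a$ of $L(\sqrt a)/L$ take values in $\mathbb F_2$. Implied constants may depend on all fixed data.

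We use Chebotarev's theorem and two standard estimates.

**(A)** If $f\ge0$ is multiplicative on squarefree ideals of $k$ and bounded on primes, then
$$\sum_{|D|\le X}f(D)\ll \frac X{\log X}\exp\Big(\sum_{|p|\le X}\frac{f(p)}{|p|}\Big).$$
The constant depends only on $k$ and the bound. This follows from [HT, Theorem 01].

**(B)** If $L$ has degree $n$ and $\psi$ is a nonprincipal narrow ray class character modulo $\mathfrak m$, then $\sum_{|\mathfrak c|\le x}\psi(\mathfrak c)\ll_L|\mathfrak m|\,x^{1-1/n}$. This is a weak form of Landau's bound [La].

By partial summation, (B) gives $L(s,\psi)\ll\log(3|\mathfrak m|)$ for $1<s\le2$. Taking $s=1+1/\log X$, we get for real $\psi$
$$\sum_{|\mathfrak q|\le X}\frac{\psi(\mathfrak q)}{|\mathfrak q|}\le\log\log(3|\mathfrak m|)+O_L(1).\tag{1}$$

## 3. The counting theorem

### 3.1 Statement

Let $K/k$ be a finite Galois extension with group $G$, and let $M$ be a finite $\mathbb F_2[G]$-module. For $\sigma\in G$ write $M^\sigma$ for the invariants and $M_\sigma=M/(\sigma-1)M$. Let $\mathcal L$ be a $G$-stable set of triples $(\sigma,m,u)$ with $\sigma\in G$, $m\in M^\sigma$ and $u\in M_\sigma$, where $G$ acts on $\sigma$ by conjugation. Assume
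$$(1,m,u)\in\mathcal L\ \Longrightarrow\ u=0.\tag{$*$}$$

Let $S$ be a finite set of places of $k$ containing those above $2$ and $\infty$ and those ramified in $K$. Assume that $\mathcal O_{L,S}$ is principal for every field $k\subseteq L\subseteq K$. In applications we enlarge $S$ to achieve this without comment.

Let $D_F$ be the product of the primes outside $S$ that ramify in $F$. For a prime $\mathfrak p$ of $K$ outside $S$, let $\sigma_{\mathfrak p}\in G$ be its Frobenius and $G_{\mathfrak p}\subset G_k$ a decomposition group above it. Evaluation at Frobenius identifies the unramified classes in $H^1(G_{\mathfrak p},M)$ with $M_{\sigma_{\mathfrak p}}$.

A class $\xi\in H^1(k,M)$ is *admissible for $F$* if it is unramified outside $S$ and $D_F$, and for every $\mathfrak p\mid D_F$
$$\xi|_{G_{\mathfrak p}}=\chi_F\,m_{\mathfrak p}+u_{\mathfrak p}\quad\text{with }(\sigma_{\mathfrak p},m_{\mathfrak p},u_{\mathfrak p})\in\mathcal L.$$
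The $m_{\mathfrak p}$ are the *labels* of $\xi$. They are its values on tame inertia generators, and $m_{\tau\mathfrak p}=\tau m_{\mathfrak p}$.

For a nonempty $G$-stable set $\mathcal A\subseteq M$, let $N_{\mathcal A}$ be the span of the differences of its elements. Put
$$\nu_\sigma(\mathcal A)=\#\{(m,u):m\in\mathcal A,\ (\sigma,m,u)\in\mathcal L\},\qquad i_\sigma(\mathcal A)=\#\operatorname{im}(N_{\mathcal A}\to M_\sigma),$$
$$w(\mathcal A)=\frac1{|G|}\sum_{\sigma\in G}\frac{\nu_\sigma(\mathcal A)}{i_\sigma(\mathcal A)}.$$

**Theorem 3.1.** *For all $F$ outside a negligible set, every admissible $\xi$ has the following property. There is a nonempty $G$-stable set $\mathcal A$ of labels of $\xi$ such that $w(\mathcal A)\ge1$ and every label of $\xi$ lies in $\mathcal A+N_{\mathcal A}$.*

### 3.2 Symbols

Let $L_{\mathfrak p}$ be the fixed field of $\sigma_{\mathfrak p}$. The prime of $L_{\mathfrak p}$ below $\mathfrak p$ has degree one over $k$ and is inert in $K$. Choose $\pi_{\mathfrak p}\in L_{\mathfrak p}$ generating $\mathfrak p\mathcal O_{K,S}$, with $\pi_{\tau\mathfrak p}=\tau\pi_{\mathfrak p}$. Then $\varpi_p=N_{L_{\mathfrak p}/k}\pi_{\mathfrak p}$ generates $p\mathcal O_{k,S}$.

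Suppose $\mathfrak p$ and $\mathfrak q$ lie over distinct primes of $k$. Let $[\mathfrak p,\mathfrak q]\in\mathbb F_2$ be the quadratic residue symbol of $\pi_{\mathfrak p}$ at the prime of $L_{\mathfrak p}L_{\mathfrak q}$ below $\mathfrak q$. It depends only on the $G$-orbit of the pair. An element of a finite field is a square exactly when its norm to a given subfield is a square. Hence
$$[\mathfrak p,\mathfrak q]\text{ is the residue symbol of }N_{L_{\mathfrak p}L_{\mathfrak q}/L_{\mathfrak q}}\pi_{\mathfrak p}\text{ at }\mathfrak q\cap L_{\mathfrak q}.\tag2$$
Both $\pi_{\mathfrak p}$ and $\pi_{\mathfrak q}$ are prime $S$-integers of $L_{\mathfrak p}L_{\mathfrak q}$. Hilbert reciprocity in that field gives
$$[\mathfrak p,\mathfrak q]+[\mathfrak q,\mathfrak p]=\sum_{v\mid S}(\pi_{\mathfrak p},\pi_{\mathfrak q})_v.\tag3$$

Let $\mathcal I_\sigma$ be the set of ideals $\mathfrak a$ of $K^\sigma$ that are products of primes $\mathfrak p\cap K^\sigma$ with $\sigma_{\mathfrak p}=\sigma$, lying over distinct primes of $k$ outside $S$. Put $\pi_{\mathfrak a}=\prod_{\mathfrak p\mid\mathfrak a}\pi_{\mathfrak p}$. The *$S$-class* of $\mathfrak a$ is the tuple of square classes of $\pi_{\mathfrak a}$ at the places above $S$. There are finitely many $S$-classes. The sum of the right side of (3) over $\mathfrak p\mid\mathfrak a$ and $\mathfrak q\mid\mathfrak b$ depends only on the $S$-classes of $\mathfrak a$ and $\mathfrak b$.

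Fix $\sigma,\sigma'\in G$ and a nonzero function $c:\langle\sigma'\rangle\backslash G/\langle\sigma\rangle\to\mathbb F_2$. For $\mathfrak a\in\mathcal I_\sigma$ and $\mathfrak b\in\mathcal I_{\sigma'}$ with coprime norms to $k$, set
$$\Psi(\mathfrak a,\mathfrak b)=\prod_{\mathfrak p\mid\mathfrak a,\ \mathfrak q\mid\mathfrak b}(-1)^{\sum_\tau c(\tau)[\tau\mathfrak p,\mathfrak q]},$$
where $\tau$ runs over the double cosets. Otherwise set $\Psi(\mathfrak a,\mathfrak b)=0$.

**Lemma 3.2.** *There are $\eta,C_0>0$, depending only on $K$, with the following property. If $X,Y\ge2$, and $\alpha,\beta$ are bounded by $1$ and supported on ideals of norm greater than $Y$, then*
$$\sum_{|\mathfrak a||\mathfrak b|\le X}\alpha(\mathfrak a)\beta(\mathfrak b)\Psi(\mathfrak a,\mathfrak b)\ll XY^{-\eta}(\log X)^{C_0}.$$

*Proof.* We follow the argument of [FI, §21]. Cut the range into $O((\log X)^2)$ boxes $A<|\mathfrak a|\le2A$, $B<|\mathfrak b|\le2B$, with $A,B\ge Y$ and $AB\le X$. Perron's formula removes the condition $|\mathfrak a||\mathfrak b|\le X$ at the cost of a factor $O(\log X)$. After fixing $S$-classes, (3) lets us exchange the two variables. So it suffices to bound the sum $\Sigma$ over one box with $A\le B$.

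Put $L=K^\sigma$, $L'=K^{\sigma'}$ and
$$\gamma_{\mathfrak a}=\prod_{c(\tau)=1}N_{L'\cdot\tau L/L'}(\tau\pi_{\mathfrak a}).$$
Let $\psi_{\mathfrak a}$ be the quadratic residue character of $\gamma_{\mathfrak a}$ on ideals of $L'$ prime to $S$ and to $N_{L/k}\mathfrak a$, extended by zero. By (2), $\Psi(\mathfrak a,\mathfrak b)=\psi_{\mathfrak a}(\mathfrak b)$.

For $\mathfrak p\mid\mathfrak a$, the valuation of $\gamma_{\mathfrak a}$ at $\tau\mathfrak p$ has parity $c(\tau)$. Hence $\psi_{\mathfrak a_1}\psi_{\mathfrak a_2}$ is nonprincipal unless $N_{L/k}\mathfrak a_1=N_{L/k}\mathfrak a_2$, which holds for $O(A^{3/2})$ pairs. Its modulus has norm $O(A^{2n})$, where $n=[K:\mathbb Q]$.

Let $\ell=n(2n+1)$ and $x=(2B)^\ell$. Hölder's inequality gives
$$|\Sigma|^\ell\ll A^{\ell-1}\Big|\sum_{|\mathfrak c|\le x}\beta'(\mathfrak c)\sum_{\mathfrak a}\alpha'(\mathfrak a)\psi_{\mathfrak a}(\mathfrak c)\Big|,$$
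where $|\alpha'|\le1$ and $\beta'$ is bounded by the $\ell$-fold divisor function. By (B),
$$\sum_{|\mathfrak c|\le x}\Big|\sum_{\mathfrak a}\alpha'(\mathfrak a)\psi_{\mathfrak a}(\mathfrak c)\Big|^2\ll A^{3/2}x+A^{2n+2}x^{1-1/n}\ll A^{3/2}x.$$
Cauchy–Schwarz now gives $\Sigma\ll AB\,A^{-1/(4\ell)}(\log X)^{O(1)}$. ∎

### 3.3 Proof of Theorem 3.1

A *type* is a quadruple $t=(\sigma,m,u,\lambda)$, where $(\sigma,m,u)\in\mathcal L$ and $\lambda$ is a $\sigma$-invariant linear form on $M$. Let $\mathcal T$ be the set of types. Choose a positive integer $J$ such that $w(\mathcal A)+|\mathcal T|/J<1$ whenever $w(\mathcal A)<1$. Put
$$Y=(\log X)^{(C_0+J|\mathcal T|+1)/\eta},\qquad Y_1=Y^{J|\mathcal T|}.$$

It suffices to count fields with $|D_F|\le X$. Each ideal $D$ equals $D_F$ for $O(1)$ fields.

Given an admissible $\xi$, call a $G$-orbit in $M$ *active* if the product of the $p\mid D_F$ whose labels lie in that orbit has norm greater than $Y_1$. Let $\mathcal A(\xi)$ be the union of the active orbits. We discard the fields with $|D_F|\le Y_1^{|M|}$, so that $\mathcal A(\xi)\neq\emptyset$. We show that $\mathcal A(\xi)$ has the required properties outside a negligible set. Fix its value $\mathcal A$, and put $N=N_{\mathcal A}$.

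**Step 1: a character sum.** Write $D=D_F$ and $F=k\big(\sqrt{\varepsilon\prod_{p\mid D}\varpi_p}\big)$, with $\varepsilon$ an $S$-unit modulo squares. Put
$$\xi_p=\operatorname{cor}_{L_{\mathfrak p}/k}(\chi_{\pi_{\mathfrak p}}m_{\mathfrak p}).$$
This is independent of the choice of $\mathfrak p\mid p$, and its restriction to $G_K$ is $\sum_{\mathfrak p\mid p}\chi_{\pi_{\mathfrak p}}m_{\mathfrak p}$. Therefore $\xi=\xi_0+\sum_{p\mid D}\xi_p$ with $\xi_0$ unramified outside $S$. There are finitely many pairs $(\varepsilon,\xi_0)$, and we fix one.

We must count ideals $D$, with equivariant data $(m_{\mathfrak p},u_{\mathfrak p})$ from $\mathcal L$ and active set $\mathcal A$, such that
$$e_{\mathfrak q}:=(\xi-\chi_Fm_{\mathfrak q})|_{G_{\mathfrak q}}-u_{\mathfrak q}\in M_{\sigma_{\mathfrak q}}$$
vanishes for one, and hence every, $\mathfrak q$ above each $q\mid D$. We detect this by averaging $(-1)^{\lambda_{\mathfrak q}(e_{\mathfrak q})}$ over the $\sigma_{\mathfrak q}$-invariant linear forms $\lambda_{\mathfrak q}$. Set $\lambda_{\tau\mathfrak q}=\tau\lambda_{\mathfrak q}$.

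For $p\ne q$, the double coset formula gives
$$\lambda_{\mathfrak q}\circ\operatorname{res}_{L_{\mathfrak q}}(\xi_p-\chi_{\varpi_p}m_{\mathfrak q})=\sum_{\mathfrak p}\lambda_{\mathfrak q}(m_{\mathfrak p}+m_{\mathfrak q})\,\chi_{N_{L_{\mathfrak p}L_{\mathfrak q}/L_{\mathfrak q}}\pi_{\mathfrak p}},$$
where $\mathfrak p$ runs over the primes above $p$ modulo $\langle\sigma_{\mathfrak q}\rangle$. By (2), the total phase is
$$\Theta=\sum_{q\mid D}\lambda_{\mathfrak q}(e_{\mathfrak q})=\sum_{q\mid D}s_q+\sum_{(\mathfrak p,\mathfrak q)}\lambda_{\mathfrak q}(m_{\mathfrak p}+m_{\mathfrak q})[\mathfrak p,\mathfrak q].\tag4$$
The last sum is over $G$-orbits of ordered pairs above distinct primes of $D$. The term $s_q$ depends only on $q$ and the data at $q$. We never need its value.

For each $p\mid D$, we also average over the choice of a prime $\mathfrak p\mid p$ and of a *colour* $j\in\{1,\dots,J\}$. Group the chosen primes by their *index* $i=(t,j)$, where $t=(\sigma_{\mathfrak p},m_{\mathfrak p},u_{\mathfrak p},\lambda_{\mathfrak p})$. The count becomes
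$$\sum_{(\mathfrak a_i)}(-1)^\Theta\prod_i\kappa_i^{\omega(\mathfrak a_i)},\qquad\kappa_i=\frac{\operatorname{ord}\sigma_i}{J\,|G|\,|M_{\sigma_i}|}\le1.\tag5$$
Here $\omega$ counts prime factors, the $\mathfrak a_i\in\mathcal I_{\sigma_i}$ have pairwise coprime norms to $k$, and $\prod|\mathfrak a_i|\le X$. In addition, for each orbit $O\subseteq M$, we have $\prod_{m_i\in O}|\mathfrak a_i|>Y_1$ if and only if $O\subseteq\mathcal A$.

Call $i$ *big* if $|\mathfrak a_i|>Y$, and split (5) according to the set of big indices. Call two types $t,t'$ *linked* if
$$c(\tau)=(\tau\lambda+\lambda')(\tau m+m')$$
is nonzero for some $\tau\in G$. This relation is symmetric, and $c$ is a function on $\langle\sigma'\rangle\backslash G/\langle\sigma\rangle$.

**Step 2: linked indices.** Suppose that two distinct big indices $i,i'$ have linked types. Fix the other variables and the $S$-classes of $\mathfrak a_i$ and $\mathfrak a_{i'}$. By (3) and (4),
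$$(-1)^\Theta=\alpha(\mathfrak a_i)\,\beta(\mathfrak a_{i'})\,\Psi(\mathfrak a_i,\mathfrak a_{i'})$$
for some signs $\alpha,\beta$, with $\Psi$ formed from $c$.

The vanishing of $\Psi$ enforces coprimality between the two variables. Every other constraint involves just one of them, or confines $|\mathfrak a_i||\mathfrak a_{i'}|$ to an interval. Apply Lemma 3.2 and sum over the other variables. The contribution is
$$\ll XY^{-\eta}(\log X)^{C_0+J|\mathcal T|}=X/\log X.$$

**Step 3: unlinked indices.** Now suppose that no two distinct big indices have linked types. Call a type *repeated* if it is big in at least two colours. A repeated type is not linked to the type of any big index, not even to itself.

Let $(\sigma,m,u,\lambda_1)$ and $(\sigma,m,u,\lambda_2)$ be repeated, with $m\in\mathcal A$. By the choice of $Y_1$, each $a\in\mathcal A$ equals $\tau m'$ for some $\tau\in G$ and some big index of type $(\sigma',m',u',\lambda')$. Then
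$$(\tau\lambda'+\lambda_1)(a+m)=0=(\tau\lambda'+\lambda_2)(a+m).$$
The elements $a+m$ span $N$, so $\lambda_1+\lambda_2$ kills $N$. Hence each triple $(\sigma,m,u)$ with $m\in\mathcal A$ underlies at most $|M_\sigma|/i_\sigma(\mathcal A)$ repeated types.

We bound this part of (5) by absolute values and apply (A). If $i$ is not big, or if $m_i\notin\mathcal A$, then $|\mathfrak a_i|\le Y_1$. These indices contribute a factor $(\log Y_1)^{O(1)}$. For each other index, Chebotarev's theorem gives
$$\sum_{|p|\le X}\ \sum_{\mathfrak p\mid p,\ \sigma_{\mathfrak p}=\sigma_i}\frac{\kappa_i}{|p|}=\frac{\log\log X}{J\,|G|\,|M_{\sigma_i}|}+O(1).$$
The coefficients of $\log\log X$ add up to at most $w(\mathcal A)$ for the repeated types, and to at most $|\mathcal T|/J$ for the rest. The contribution is therefore
$$\ll X(\log X)^{w(\mathcal A)+|\mathcal T|/J-1}(\log\log X)^{O(1)}.$$
By Steps 2 and 3, the fields having an admissible $\xi$ with $w(\mathcal A(\xi))<1$ form a negligible set.

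**Step 4: the remaining labels.** Suppose some label of $\xi$ lies outside $\mathcal A+N$. Write $D=D_1D_2$, where $D_2$ is the product of the primes with labels in $\mathcal A$. Then $|D_1|\le Y_1^{|M|}$.

The set $\mathcal A$ maps to a single $G$-invariant element $\bar a\in M/N$. The class $\bar\xi=(\xi\bmod N)-\chi_F\bar a$ is unramified outside $S$ and $D_1$, and it is ramified at some prime of $D_1$. Composing $\bar\xi|_{G_K}$ with a suitable linear form gives a nontrivial quadratic character $\psi$ of $K$, unramified outside $S$ and $D_1$. Given $D_1$, there are $O(2^{|G|\omega(D_1)})$ such characters.

Regard $\psi$ as a ray class character, with modulus of norm $(\log X)^{O(1)}$. If $q\mid D_2$ splits completely in $K$, then $(*)$ gives $\psi(\mathfrak q)=1$ for all $\mathfrak q\mid q$. So $D_2$ is coprime to the set $\mathcal Q$ of completely split $q$ having a factor $\mathfrak q$ with $\psi(\mathfrak q)=-1$. By (1),
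$$\sum_{q\in\mathcal Q,\ |q|\le\sqrt X}\frac1{|q|}\ge\frac{\log\log X}{2|G|}-O(\log\log\log X).$$
By (A), the number of $D_2$ is
$$\ll\frac X{|D_1|}(\log X)^{-1/(2|G|)}(\log\log X)^{O(1)}.$$
Summing over $\psi$ and $D_1$ costs a further factor $(\log\log X)^{O(1)}$. So these fields also form a negligible set. ∎

## 4. Double covers of the line

**Proposition 4.1.** *Let $\varphi:C\to\mathbb P^1$ be a $k$-morphism of degree $2$, with $C$ of genus at least $3$. The fields $k(P)$, for quadratic points $P$ with $\varphi(P)\in\mathbb P^1(k)$, form a negligible set.*

*Proof.* Write $C$ as $y^2=cf(x)$, with $f$ monic and separable of even degree $n\ge8$. We consider the fields $F=k(\sqrt{cf(x)})$ with $x\in k$. Let $\Omega$ be the set of roots of $f$. Let $K$ be generated by $\Omega$, $\sqrt c$ and all $\sqrt{\theta-\theta'}$ with $\theta,\theta'\in\Omega$. Choose $S$ so that the roots are $S$-integers, and so that $c$ and the differences of distinct roots are $S$-units.

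Let $M=\mathbb F_2^\Omega/\langle(1,\dots,1)\rangle$, with generators $e_\theta$. Let $\xi\in H^1(k,M)$ be the image of the Kummer class of $(x-\theta)_{\theta\in\Omega}$. This is the usual two-cover descent map [BS].

*Admissibility.* Let $\mathfrak p$ lie outside $S$. If $v_{\mathfrak p}(x)<0$, then all the $x-\theta$ have the same valuation, so $\xi$ and $F$ are unramified. Otherwise at most one $x-\theta_0$ has positive valuation, and each of $\xi$ and $F$ ramifies exactly when that valuation is odd.

In the ramified case $\sigma_{\mathfrak p}$ fixes $\theta_0$. By Hensel's lemma, $\xi-\chi_Fe_{\theta_0}$ is locally the Kummer class of the vector with entry $cf'(\theta_0)$ at $\theta_0$ and entry $\theta_0-\theta$ at $\theta\neq\theta_0$. These entries are squares in $K$. So this class is an element $u(\sigma_{\mathfrak p},\theta_0)\in M_{\sigma_{\mathfrak p}}$ depending only on its two arguments, and $u(1,\theta_0)=0$. Thus $\xi$ is admissible for
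$$\mathcal L=\{(\sigma,e_\theta,u(\sigma,\theta)):\sigma\theta=\theta\},$$
which satisfies $(*)$.

*Weights.* Let $\mathcal A=\{e_\theta:\theta\in B\}$, where $B\subseteq\Omega$ is $G$-stable and $b=|B|\ge3$. Then $\nu_\sigma=|B^\sigma|$. We claim that $\nu_\sigma\le i_\sigma$. The linear forms on $M_\sigma$ are given by the $\sigma$-stable subsets of $\Omega$ of even size.

* If $\nu_\sigma\le1$, the claim is trivial.
* If $\nu_\sigma\ge3$, the two-element subsets of $B^\sigma$ separate the $e_\theta$ with $\theta\in B^\sigma$. So $i_\sigma\ge\nu_\sigma$.
* If $B^\sigma=\{\theta,\theta'\}$ has two elements, then $B$ contains another $\sigma$-orbit $O$. One of $O$ and $O\cup\{\theta\}$ has even size, and it is a nonempty proper subset of $B$. It gives a form that is nonzero on $N_{\mathcal A}$, so $i_\sigma\ge2$.

For $\sigma=1$, the ratio $\nu_\sigma/i_\sigma$ is $b/2^{b-1}$ if $b<n$, and $n/2^{n-2}$ if $b=n$. Both are less than $1$. Hence $w(\mathcal A)<1$.

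*Conclusion.* A subset of $M$ with one or two elements is its own affine span. By Theorem 3.1, outside a negligible set of $F$, the class $\xi$ has at most two distinct labels. Choose six roots $\theta$ for which $e_\theta$ is not a label. The product of the six factors $x-\theta$ has even valuation at every prime of $K$ outside $S$. So $x$ comes from a $K$-point on one of finitely many genus two curves
$$\varepsilon y^2=\prod_{j=1}^6(x-\theta_j),\qquad\varepsilon\in\mathcal O_{K,S}^\times/\text{squares}.$$
By Faltings' theorem [F1], only finitely many $x$ remain. ∎

## 5. Double covers of elliptic curves

**Proposition 5.1.** *Let $\varphi:C\to E$ be a $k$-morphism of degree $2$ to an elliptic curve, with $C$ of genus at least $2$. The fields $k(P)$, for quadratic points $P$ with $\varphi(P)\in E(k)$, form a negligible set.*

*Proof.* Write $k(C)=k(E)(\sqrt f)$. The set $\Omega$ of geometric points where $f$ has odd order is nonempty. Ignoring finitely many $R\in E(k)$, we consider the fields $F_R=k(\sqrt{f(R)})$. We use two standard facts.

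First, fix a nonzero function $h$ on $E$ and a finite set $\Sigma$ containing its zeros and poles. Fix a uniformizer $t_Q$ at each $Q\in\Sigma$, and let $c_Q$ be the leading coefficient of $h$ there. By spreading out, the following holds for all but finitely many primes $\mathfrak p$ and all $R\in E(k)\setminus\Sigma$. If $R$ is congruent to no point of $\Sigma$, then $h(R)$ is a $\mathfrak p$-unit. If $R\equiv Q\in\Sigma$, then $c_Q$ is a $\mathfrak p$-unit and
$$h(R)/t_Q(R)^{\operatorname{ord}_Qh}\equiv c_Q\pmod{\mathfrak p}.\tag6$$

Second, let $T=\varprojlim E[n]$. Over any number field of definition, the Galois image in $\operatorname{Aut}T$ contains an open subgroup of the scalars $\widehat{\mathbb Z}^\times$. This follows from [Se] and the theory of complex multiplication.

The group $\Lambda=E(k)\otimes\widehat{\mathbb Z}$ is compact. So it suffices to find, for each $\hat R\in\Lambda$, an integer $n$ such that the $F_R$ with $R\in\hat R+n\Lambda$ form a negligible set.

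**Case 1: $\hat R\notin\Omega\cap E(k)$.** The argument here is close to [St, §3]. Let $K=k(\Omega)$. For every $Q\in\Omega$ we have $\hat R-Q\ne0$ in $E(K)\otimes\widehat{\mathbb Z}$, since equality would force $Q$ to be Galois invariant. Let $\kappa_Q:G_K\to T$ be a Kummer cocycle for $\hat R-Q$. It is not a coboundary. We claim that some $g\in G_K$ satisfies
$$\kappa_Q(g)\notin(g-1)T\quad\text{for all }Q\in\Omega.\tag7$$

Let $G_\infty$ be the kernel of the action of $G_K$ on $T$. Choose $z\in G_K$ acting as a scalar $\mu$ whose components $\mu_\ell$ all have infinite order. Each $\kappa_Q|_{G_\infty}$ is a homomorphism to a torsion-free group. If it is nonzero, its kernel has measure zero. Choose $g_0\in G_\infty$ outside these kernels, and put $g_j=g_0z^{j!}$, so that $g_j\to g_0$.

If $\kappa_Q|_{G_\infty}\ne0$, then $\kappa_Q(g_j)\notin(g_j-1)T$ for large $j$. Otherwise compactness of $T$ would give $\kappa_Q(g_0)\in(g_0-1)T=0$.

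If $\kappa_Q|_{G_\infty}=0$, then $\kappa_Q(zg)=\kappa_Q(gz)$ for all $g$. Hence $\kappa_Q(g)=(g-1)t$, where $t=(\mu-1)^{-1}\kappa_Q(z)\in\prod_\ell(T_\ell\otimes\mathbb Q_\ell)$. We have $t\notin T$, so $\kappa_Q(g_j)=(\mu^{j!}-1)t\notin(g_j-1)T$. This proves (7).

Choose $n$ such that (7) still holds modulo $nT$. By Chebotarev's theorem, for a positive density of primes $\mathfrak p$ of $K$, all the classes $\kappa_Q\bmod n$ are nontrivial at $\mathfrak p$. For $R\in\hat R+n\Lambda$, this says $R-Q\notin nE(K_{\mathfrak p})$. At good primes not dividing $n$ the kernel of reduction is $n$-divisible, so $R\not\equiv Q\pmod{\mathfrak p}$ for all $Q\in\Omega$.

By (6), the fields $F_R$ are therefore unramified at all but finitely many primes of a fixed Chebotarev set of positive density. They form a negligible set by (A).

**Case 2: $\hat R\in\Omega\cap E(k)$.** Translate so that $\hat R=O$. We take $n=3^{j+1}$, with $j$ chosen below, and write $R=3R'$ with $R'\in3^jE(k)$.

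Put $f_1=f\circ[3]$. It has odd order at every point of $E[3]$. Let $h\in k(E)$ be the third division polynomial, with divisor $\sum_{Q\in E[3]}(Q)-9(O)$. Let $\Sigma$ consist of the zeros and poles of $f_1$ and $h$. Choose a finite Galois extension $K_0/k$ over which $\Sigma$ and the $t_Q$ are defined pointwise, and in which all leading coefficients of $f_1$ and $h$ on $\Sigma$ are squares. This field does not depend on $j$.

Take $K=K_0(E[3^j])$, $M=\mathbb F_2$ and $\xi=\chi_{h(R')}$. For $S$ large, (6) gives the following at primes $p\notin S$.

* If $\xi$ ramifies at $p$, then $R'$ reduces to a point of order $3$, and $F_R$ also ramifies at $p$. Since $R'\in3^jE(k)$, it follows that $3^j$ divides $\#E(\mathbb F_p)=\det(1-\mathrm{Frob}_p\mid T_3)$.
* If $p$ ramifies in $F_R$ and splits completely in $K_0$, then locally $\xi$ equals $0$ or $\chi_{F_R}$.

So $\xi$ is admissible for the set $\mathcal L$ of triples $(\sigma,m,u)$ such that $u=0$ if $\sigma|_{K_0}=1$, and $m=0$ unless $\det(1-\sigma\mid E[3^j])=0$. This set satisfies $(*)$.

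Let $\beta_j$ be the proportion of $\sigma$ for which that determinant vanishes. As $j\to\infty$, it decreases to the Haar measure of $\{g:\det(1-g\mid T_3)=0\}$. This measure is zero, because the $3$-adic image contains an infinite closed group of scalars, each coset of which has at most two elements with eigenvalue $1$. Choose $j$ with $\beta_j<1/(2[K_0:k])$. Then
$$w(\{1\})\le2\beta_j<1,\qquad w(\{0,1\})\le1-\frac1{2[K_0:k]}+\beta_j<1.$$

By Theorem 3.1, outside a negligible set of fields, all labels are $0$. Then $h(R')$ is an $S$-unit times a square. The finitely many curves $\varepsilon y^2=h$ are double covers of $E$ branched at eight points, so they have genus $5$. By Faltings' theorem, only finitely many $R'$ remain. ∎

## 6. Lifting quadratic points to étale covers

**Proposition 6.1.** *Let $U$ and $\mathcal U$ be as in Theorem 1.2. There are finitely many geometrically connected finite étale covers $U'\to U$ over $k$, each of degree at least $2$, with the following property. For $F$ outside a negligible set, every $P\in\mathcal U(\mathcal O_{F,S_0})$ lifts to an $F$-point of one of them.*

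### 6.1 A finite group

Let $\Pi$ be the étale fundamental group of $U$, and let $\Pi_1$ be the geometric fundamental group. Put $\Pi_{i+1}=\Pi_i^2[\Pi_1,\Pi_i]$, taking closures, and
$$\Gamma=\Pi_1/\Pi_3,\qquad Z=\Pi_2/\Pi_3,\qquad V=\Gamma/Z,\qquad\Gamma'=[\Gamma,\Gamma].$$
Since $U$ is hyperbolic, $\Pi_1$ has torsion-free abelianization and maps onto a free profinite group of rank two. So the finite group $\Gamma$ has these properties.

1. $Z$ is central of exponent $2$, and consists of the elements $a^2c$ with $a\in\Gamma$ and $c\in\Gamma'$.
2. If $a^2\in\Gamma'$ then $a\in Z$, because $\Gamma/\Gamma'$ is free over $\mathbb Z/4$.
3. $\Gamma$ is not abelian, because it maps onto the dihedral group of order $8$.

Divide $\Pi/\Pi_3$ by an open normal subgroup meeting $\Gamma$ trivially. This gives a finite quotient $H$ of $\Pi$ containing $\Gamma$, such that $G_0=H/\Gamma$ is a quotient of $G_k$. Define
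$$\mathcal W^0=H\times_{G_0}H,\qquad\mathcal W=\mathcal W^0\rtimes\langle\iota\rangle,$$
where the involution $\iota$ exchanges the factors. Consider the normal subgroups
$$\mathcal N=\{(a,a')\iota^e:\ a,a'\in\Gamma,\ aa'\in\Gamma',\ e\in\mathbb F_2\},\qquad\Delta=\{(z,z):z\in Z\}.$$
Put $M=\mathcal N/\Delta$, and write $[x]$ for the class of $x$. Define homomorphisms $v:M\to V$ and $e:M\to\mathbb F_2$ by sending $[(a,a')\iota^e]$ to $aZ$ and to $e$. The restriction of $v$ to $\ker e$ is $\mathcal W$-equivariant, where $\mathcal W$ acts on $V$ through $G_0$.

The involutions in $(\Gamma\times\Gamma)\iota$ are the elements $\iota_\gamma=(\gamma,\gamma^{-1})\iota$. Let $\Omega\subset M$ be the set of their classes.

**Lemma 6.2.**

(a) *$M$ is an elementary abelian $2$-group.*

(b) *$v$ maps $\Omega$ bijectively onto $V$. If $[\iota_\gamma]=[\iota_{\gamma'}]$, then $\iota_\gamma$ and $\iota_{\gamma'}$ are conjugate in $\mathcal N$.*

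(c) *An element of $\mathcal N\cap\mathcal W^0$ that commutes with some $\iota_\gamma$ lies in $\Delta$.*

(d) *$v$ is not injective on the span of the differences of elements of $\Omega$.*

*Proof.* (a) If $aa'=c\in\Gamma'$, then $(a,a')^2=(a^2,a^2)$ and $((a,a')\iota)^2=(c,c)$. Both lie in $\Delta$.

(b) The first claim follows from $(z,z)\iota_\gamma=\iota_{z\gamma}$. Conjugation by $(a,a')$ sends $\iota_\gamma$ to $\iota_{a\gamma a'^{-1}}$. Take $a'=a^{-1}c$ with $c\in\Gamma'$. By property 1, the subscript ranges over all of $\gamma Z$.

(c) If $(a,a')$ commutes with $\iota_\gamma$, then $a'=\gamma^{-1}a\gamma$. So $aa'\in\Gamma'$ gives $a^2\in\Gamma'$. By property 2, $a=a'\in Z$.

(d) Choose $a,b\in\Gamma$ that do not commute. Then $[\iota_1]+[\iota_a]+[\iota_b]+[\iota_{ab}]=[(1,a^{-1}b^{-1}ab)]$ is a nonzero element of $\ker v$. ∎

### 6.2 Proof of Proposition 6.1

*The cocycle of a point.* Enlarge $S_0$ so that the cover with group $H$ extends to a finite étale cover of $\mathcal U$, and so that $G_k\to G_0$ is unramified outside $S_0$. A point $P\in\mathcal U(\mathcal O_{F,S_0})$ gives a section $G_F\to\Pi$. The composite $s:G_F\to H$ is unramified outside $S_0$.

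Choose $\tau\in G_k\setminus G_F$ and $b\in H$ with the same image in $G_0$. Define the induced homomorphism $\rho:G_k\to\mathcal W$ by
$$\rho(g)=\begin{cases}\big(s(g),\ b\,s(\tau^{-1}g\tau)\,b^{-1}\big)&\text{if }g\in G_F,\\ \big(s(g\tau)\,b^{-1},\ b\,s(\tau^{-1}g)\big)\,\iota&\text{if }g\notin G_F.\end{cases}$$
For an inertia group $I$ outside $S_0$ we have $\rho(I\cap G_F)=1$. So $\rho(I)$ is trivial if $F$ is unramified there, and otherwise it is generated by some $\iota_\gamma$.

In particular $\rho\bmod\mathcal N$ is unramified outside $S_0$. By Hermite's theorem it has finitely many possibilities. We treat each one separately, and fix one homomorphism $\rho_0:G_k\to\mathcal W$ that lifts it.

Let $K$ be the fixed field of $\ker\rho_0$, and identify $G$ with the image of $\rho_0$. It acts on $M$ by conjugation. Choose $S\supseteq S_0$ as in Section 3. Then $\xi(g)=[\rho(g)\rho_0(g)^{-1}]$ is a cocycle with values in $M$.

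*Admissibility.* Let $\mathcal L$ consist of the triples
$$(\sigma,\ [\iota_\gamma],\ [y\sigma^{-1}]\bmod(\sigma-1)M),$$
where $\sigma\in G$, $\gamma\in\Gamma$, and $y\in\mathcal W^0\cap\mathcal N\sigma$ commutes with $\iota_\gamma$. This set is $G$-stable, and $\sigma$ fixes $[\iota_\gamma]$ because $y$ does.

For $\mathfrak p\mid D_F$, choose a Frobenius element $\phi\in G_{\mathfrak p}\cap G_F$. It normalizes inertia, so $y=\rho(\phi)$ commutes with the generator $\iota_\gamma$ of $\rho(I)$. The cocycle $\xi-\chi_F[\iota_\gamma]$ on $G_{\mathfrak p}$ vanishes on $I$ and takes the value $[y\sigma_{\mathfrak p}^{-1}]$ at $\phi$. Thus $\xi$ is admissible.

In a triple of $\mathcal L$, the pair $(\sigma,m)$ determines $u$. Indeed, suppose $(\gamma,y)$ and $(\gamma',y')$ give the same $(\sigma,m)$. Conjugating $y$ by an element of $\mathcal N$ does not change the class of $[y\sigma^{-1}]$ in $M_\sigma$. So by Lemma 6.2(b) we may assume $\gamma=\gamma'$. Then $y'y^{-1}\in\Delta$ by Lemma 6.2(c). For $\sigma=1$ we may take $y=1$, which proves $(*)$.

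*Weights.* Let $\mathcal A\subseteq\Omega$ be nonempty and $G$-stable, with $v(N_{\mathcal A})=V$. We show that $w(\mathcal A)<1$. We have just seen that $\nu_\sigma\le|\mathcal A^\sigma|$.

Suppose $m_0\in\mathcal A^\sigma$. The linear map $M\to V$ given by $x\mapsto v(x+e(x)m_0)$ is $\sigma$-equivariant. It is injective on $\Omega$ and maps $N_{\mathcal A}$ onto $V$. Hence
$$\nu_\sigma\le|V^\sigma|=|V_\sigma|\le i_\sigma.$$
For $\sigma=1$, equality would force $\mathcal A=\Omega$ with $v$ injective on $N_{\mathcal A}$. This contradicts Lemma 6.2(d). So $w(\mathcal A)<1$.

*Lifting.* By Theorem 3.1, for $F$ outside a negligible set there is a $G$-stable $\mathcal A\subseteq\Omega$ such that all labels lie in $\mathcal A+N_{\mathcal A}$ and $W=v(N_{\mathcal A})$ is a proper submodule of $V$. Let $\Gamma_W\subset\Gamma$ be the preimage of $W$. It is normal in $H$.

In $\mathcal W/(\Gamma_W\times\Gamma_W)$, the set $\mathcal A+N_{\mathcal A}$ maps to a single involution $\iota'$. Conjugation by $\rho(g)$ and by $\rho_0(g)$ agree on $M$, and $\mathcal A$ is $G$-stable. So $\iota'$ commutes with the image of $\rho$.

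Therefore $g\mapsto\rho(g)\,\iota'^{\,\chi_F(g)}$ is a homomorphism to $\mathcal W^0/(\Gamma_W\times\Gamma_W)$, and it is unramified outside $S$. Its first coordinate is a homomorphism $s':G_k\to H/\Gamma_W$ that lifts $G_k\to G_0$ and extends $s\bmod\Gamma_W$. By Hermite's theorem there are finitely many pairs $(W,s')$.

Let $\Pi'\subset\Pi$ be the open subgroup on which the quotient map $\Pi\to H/\Gamma_W$ agrees with the composite of $\Pi\to G_k$ and $s'$. It surjects onto $G_k$ and has index $|V/W|\ge2$. So it defines a geometrically connected étale cover $U'\to U$ over $k$ of that degree. It contains the image of the section attached to $P$, so $P$ lifts to $U'(F)$. ∎

## 7. Proof of the main theorems

The next lemma is a standard refinement of the theorem of Harris and Silverman [HS]. We include a proof.

**Lemma 7.1.** *Let $C/k$ be projective of genus at least $3$. There are finitely many $k$-morphisms of degree $2$, from $C$ to $\mathbb P^1$ or to elliptic curves, such that all but finitely many quadratic points have a rational image under one of them.*

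*Proof.* A quadratic point and its conjugate give a $k$-point of the surface $W_2\subset\operatorname{Pic}^2_C$ of effective classes. Faltings [F2] proved that the rational points of a subvariety of an abelian variety lie in finitely many rational translates of abelian subvarieties contained in it. The surface $W_2$ is not such a translate, since its differences generate the Jacobian. So all but finitely many points of $W_2(k)$ lie on finitely many translates $E\subset W_2$ of elliptic curves.

Each class in $W_2$ contains one effective divisor, except for the hyperelliptic class if there is one. If that class contains rational divisors, they are the rational fibres of a $k$-morphism $C\to\mathbb P^1$ of degree $2$.

It remains to treat one of the curves $E$. It lifts to a family of effective divisors $D_e$, $e\in E$, defined over $k$. Each point of $C$ lies in only finitely many $D_e$. Otherwise it would be a fixed point of the family, and $E$ would dominate $C$.

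For fixed $a\in E(\bar k)$, the divisors $D_e+D_{a-e}$ are linearly equivalent and have no common point. By Clifford's theorem, at most one class of degree $4$ has a linear system of dimension at least $2$. So for all but at most one $a$, these divisors lie in a base-point-free pencil.

Suppose $D_e$ and $D_{e'}$ share a point. Choose such an $a$ with $D_{a-e}$ disjoint from $D_{e'}$. Two members of a base-point-free pencil that share a point are equal. Hence $D_{e'}\le D_e+D_{a-e}$, and so $e'=e$. Thus every point of $C$ lies in exactly one $D_e$. This defines a $k$-morphism $C\to E$ of degree $2$ with fibres $D_e$. ∎

*Proof of Theorems 1.1 and 1.2.* A finite étale cover of $U$ extends to a finite cover of $\mathcal U$ after enlarging $S_0$, and lifts of integral points are then integral. A lift of a point not defined over $k$ is not defined over $k$. Each cover in Proposition 6.1 at least doubles $2g-2+r$. Applying that proposition three times, we reduce to finitely many curves with $2g-2+r\ge8$. Each of them has $g\ge3$ or $r\ge6$.

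If $g\ge3$, apply Lemma 7.1 and Propositions 4.1 and 5.1 to the smooth compactification.

If $r\ge6$, we use a theorem of Corvaja and Zannier [CZ, Corollary 1]: an affine curve over a number field with at least five points at infinity has only finitely many $S$-integral points of degree at most two over that field. We apply it over a finite extension of $k$ over which the punctures are rational. So only finitely many $F$ occur.

A finite union of negligible sets is negligible. This proves Theorem 1.2. Theorem 1.1 follows by taking a proper model. ∎
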